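\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Irr}{\mathcal O}
\newcommand{\be}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\Rep}{Rep}
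\DeclareMathOperator{\re}{Re}

\title{Counting Module Categories:\\ Lagrangian Algebras, Entropy, and Intermediate Subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a unitary fusion category of dimension $D$ has at most
$\prod_{m\geq1}(1+(D-1)2^{-m})\leq 13\,D^{(\log_2D-1)/2}$
indecomposable module categories. This is optimal up to a constant factor. For $k\geq26$ we find the exact maximum in dimension at most $2^k$, and show that only the category of $\mathbb F_2^k$-graded vector spaces attains it. We deduce sharp bounds for the rank of the module Grothendieck ring of a unitary modular category, for the number of its Lagrangian algebras, and for the order of its group of braided autoequivalences. The proof applies monotonicity of relative entropy to vectors fixed by pure braid groups. A related argument shows that an irreducible subfactor of index $n$ has at most $n^{(1/4+o(1))\log_2n}$ intermediate subfactors, where the constant $1/4$ is optimal.
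\end{abstract}

\tableofcontents

\section{Introduction}

Let $\A$ be a fusion category over $\mathbb C$. All module categories in this paper are finite and semisimple, and $\log$ denotes the logarithm to base $2$. By Ocneanu rigidity \cite{ENO1}, the number
\[
N(\A):=\#\{\text{equivalence classes of indecomposable $\A$-module categories}\}
\]
is finite. It equals the number of Lagrangian algebras in the Drinfeld center $\Z(\A)$ \cite[Proposition~4.8]{DMNO}, or, in physical terms, the number of gapped boundaries of the corresponding topological phase.

For a non-degenerate braided fusion category $\B$, the number $N(\B)$ is the rank of the Grothendieck ring $K^{\mathrm{mod}}(\B)$ of module categories. Chinburg and Nikshych \cite{CN} describe this ring in terms of the poset $\mathfrak{Et}(\B)$ of connected \'etale algebras and the braided autoequivalence groups of the localizations of $\B$. We ask how large the ring and these data can be.

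For a pointed category $\Vect_G^\omega$, the question reduces to counting subgroups and $2$-cocycles \cite{O1}. A subgroup is generated by at most $\log|G|$ elements, which leads to a bound $|G|^{O(\log|G|)}$. An algebra in a general fusion category has no elements to choose from. The known finiteness proofs show instead that algebras are isolated points of a variety, or are far apart in a normed space. The estimates obtained in this way are at least exponential.

We show that every unitary fusion category obeys the bound suggested by groups. Put
\begin{equation}\label{eqn:Psi}
\Psi(x):=\prod_{m\geq1}\Bigl(1+\frac{x-1}{2^m}\Bigr),\qquad x\geq1.
\end{equation}
If $\A$ is unitary of dimension $D$, then
\[
N(\A)\ \leq\ \sum_{\M}\frac{D}{|\Aut(\M)|}\ \leq\ \Psi(D)\ \leq\ 13\,D^{(\log D-1)/2}.
\]
The sum is over indecomposable module categories, and $\Aut(\M)$ is the group of isomorphism classes of module autoequivalences of $\M$ (Theorem~\ref{thm:mass}). Consequently, for a unitary modular category $\B$, the rank of $K^{\mathrm{mod}}(\B)$, the size of $\mathfrak{Et}(\B)$, and the order of $\Aut^{\mathrm{br}}(\B)$ are all at most $\Psi(\dim\B)$.

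For $\A=\Vect_{\mathbb F_2^k}$ one has $N(\A)=\prod_{j=0}^{k-1}(1+2^j)$, and $\Psi(D)$ exceeds this by a factor less than $2.39$. When $k\geq26$, this category has strictly more module categories than any other unitary fusion category of dimension at most $2^k$ (Theorem~\ref{thm:extremal}). In other words, $k$ copies of the toric code have more gapped boundaries than any other unitary modular category of the same or smaller dimension.

The proof replaces a generating set of a subgroup by a sequence of random elements, a notion which does have a categorical counterpart. In Section~\ref{sect:states} we attach to each module category a state on a tower of algebras built from $\Z(\A)$. The inner products of these states at the first level form the Gram matrix of Lagrangian algebras which appears in \cite{CN}. At high levels the states become orthogonal. All of them are supported on vectors fixed by pure braids. We show that each earlier strand halves the chance that a new strand outside the Lagrangian algebra satisfies this constraint. Thus the $m$-th strand carries at most $\log(1+(D-1)2^{-m})$ new bits of information about the module category. Summing over $m$ gives $\Psi(D)$ (Section~\ref{sect:number}).

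A similar halving argument works without a braiding and without finite depth. In Section~\ref{sect:subalgebras} we use it to count the subalgebras of a fixed algebra. It follows that an irreducible subfactor of index $n$ has at most
\[
150\,(32n)^{\frac14\log(32n)}
\]
intermediate subfactors (Corollary~\ref{cor:subfactors}). The best earlier bound known to us is $9^n$ \cite{BDLR}. The constant $1/4$ is the same as for subgroups of a finite group and cannot be lowered. The extremal examples are treated in Section~\ref{sect:extremal}.

Unitarity is essential to both arguments, and we do not know whether the bounds hold without it. Weakly group-theoretical categories \cite{GHR}, WZW categories, and the categories of finite depth subfactors are all unitary.

\section{Module categories, Lagrangian algebras, and states}
\label{sect:states}

Our reference for fusion categories is \cite{EGNO}. Associators are suppressed. We write $X^*$ for the dual of an object, $f^\dagger$ for the adjoint of a morphism, and $\Irr(\A)$ for a set of representatives of the simple objects of $\A$. Traces $\Tr$, partial traces $\ptr$, and dimensions $d_X$ refer to the canonical spherical structure of a unitary category.

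\subsection{The Morita context of a unitary fusion category}

Fix a unitary fusion category $\A$ of dimension $D$, and put $\B:=\Z(\A)$. Let $\M_1,\dots,\M_N$ represent the indecomposable $\A$-module categories. We recall the standard facts that we need.

Each $\M_i$ is the category of modules over a connected separable algebra $Q_i$ in $\A$, and every such algebra is isomorphic to a Q-system \cite{CGGH}. The bimodules over $\bigoplus_iQ_i$ therefore form a unitary multifusion category $\E=\bigoplus_{i,j}\E_{ij}$, with simple units $\be_i\in\E_{ii}$. The component $\E_{ij}$ is the category of module functors from $\M_i$ to $\M_j$. By \cite{M1},
\begin{equation}\label{eqn:component}
\sum_{Y\in\Irr(\E_{ij})}d_Y^2=D\qquad\text{for all }i,j.
\end{equation}
A simple object $Y$ has $d_Y\geq1$, with equality exactly when the corresponding functor is an equivalence. In particular, $|\Aut(\M_i)|\leq D$.

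The category $\B$ is unitary and modular. Its twist $\theta$ satisfies
\begin{equation}\label{eqn:Gauss}
\sum_{X\in\Irr(\B)}d_X^2=D^2,\qquad \sum_{X\in\Irr(\B)}d_X^2\theta_X=D;
\end{equation}
see \cite{M2}. By Morita invariance of the center, $\B\simeq\Z(\E)$. Thus an object $X\in\B$ has components $F_i(X)\in\E_{ii}$ and unitary half-braidings
\[
\sigma_X(Y):F_i(X)\ot Y\longrightarrow Y\ot F_j(X),\qquad Y\in\E_{ij}.
\]
Each $F_i$ is a unitary tensor functor, so it preserves traces and partial traces. It sends the braiding $c_{X,Z}$ to $\sigma_X(F_i(Z))$.

The image of $\be_i$ under the adjoint of $F_i$ is the Lagrangian algebra $L_i$ of $\M_i$. It has dimension $D$ and trivial twist, and $F_j(L_i)\cong\bigoplus_{Y\in\Irr(\E_{ij})}Y^*\ot Y$. Hence
\begin{equation}\label{eqn:rank}
\dim\Hom_\B(L_j,L_i)=|\Irr(\E_{ij})|.
\end{equation}
For $X\in\Irr(\B)$, choose an orthonormal basis $U_i(X)$ of $\Hom(\be_i,F_i(X))$. Its size $n_i(X)$ is the multiplicity of $X$ in $L_i$. Therefore
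\begin{equation}\label{eqn:L}
\sum_{X\in\Irr(\B)}d_Xn_i(X)=D,\qquad \theta_X=1\ \text{ if }\ n_i(X)\neq0.
\end{equation}

\subsection{Orthogonality relations}

Let $X,X'\in\B$ and let $f:F_i(X')\to F_i(X)$ be a morphism in $\E_{ii}$. For $Y\in\E_{ij}$, put
\[
f^Y:=\sigma_X(Y)(f\ot\id_Y)\sigma_{X'}(Y)^\dagger:\ Y\ot F_j(X')\longrightarrow Y\ot F_j(X).
\]

\begin{lemma}\label{lem:averaging}
There is a morphism $\Phi_i(f):X'\to X$ in $\B$ such that, for every $j$,
\begin{equation}\label{eqn:averaging}
F_j(\Phi_i(f))=\frac1D\sum_{Y\in\Irr(\E_{ij})}d_Y\ptr_Y(f^Y).
\end{equation}
It satisfies $\Tr(g\,\Phi_i(f))=\Tr(F_i(g)f)$ for all $g:X\to X'$ in $\B$.
\end{lemma}

\begin{proof}
Denote the right-hand side of \eqref{eqn:averaging} by $f_j$. For $Z\in\E_{jk}$, multiplicativity of half-braidings gives
\[
\sigma_X(Z)(f_j\ot\id_Z)\sigma_{X'}(Z)^\dagger=\frac1D\sum_{Y\in\Irr(\E_{ij})}d_Y\ptr_Y(f^{Y\ot Z}).
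\]
Write $\id_{Y\ot Z}=\sum tt^\dagger$ with isometries $t:Y'\to Y\ot Z$, where $Y'\in\Irr(\E_{ik})$. By naturality, $f^{Y\ot Z}=\sum(t\ot\id)f^{Y'}(t^\dagger\ot\id)$. Moving $t$ and $t^\dagger$ around the loop of the partial trace replaces $t$ by its rotation $t':Y^*\to Z\ot Y'^*$. For fixed $Y'$, the morphisms $(d_Y/d_{Y'})^{1/2}t'$ are isometries decomposing $Z\ot Y'^*$. Hence $\sum_{Y,t}d_Yt't'^\dagger=d_{Y'}\id$, and the displayed expression equals $\id_Z\ot f_k$. Thus $(f_j)_j$ is a morphism in $\Z(\E)$.

Since $g$ commutes with half-braidings, $g\,\Phi_i(f)=\Phi_i(F_i(g)f)$. The trace identity now follows from \eqref{eqn:component}.
\end{proof}

For $Y\in\Irr(\E_{ij})$, $u:\be_i\to F_i(X)$, and $v:\be_j\to F_j(X)$, define a scalar $s_Y(u,v)$ by
\[
(\id_Y\ot v^\dagger)\,\sigma_X(Y)\,(u\ot\id_Y)=s_Y(u,v)\,\id_Y.
\]
The formula for the half-braiding of a tensor product gives
\begin{equation}\label{eqn:multiplicative}
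s_Y(u_1\ot u_2,v_1\ot v_2)=s_Y(u_1,v_1)\,s_Y(u_2,v_2).
\end{equation}
If also $u':\be_i\to F_i(X')$ and $v':\be_j\to F_j(X')$, then \eqref{eqn:averaging} gives
\begin{equation}\label{eqn:coefficient}
v^\dagger F_j\bigl(\Phi_i(uu'^\dagger)\bigr)v'=\frac1D\sum_{Y\in\Irr(\E_{ij})}d_Y^2\,s_Y(u,v)\,\overline{s_Y(u',v')}.
\end{equation}

\begin{proposition}\label{prop:orthogonality}
For $Y\in\Irr(\E_{ij})$,
\begin{equation}\label{eqn:column norm}
\sum_{X\in\Irr(\B)}d_X\sum_{u\in U_i(X),\,v\in U_j(X)}|s_Y(u,v)|^2=\frac{D}{d_Y^2}.
\end{equation}
For $Y\in\Irr(\E_{ii})$ with $Y\not\cong\be_i$,
\begin{equation}\label{eqn:vanishing}
\sum_{X\in\Irr(\B)}d_X\sum_{u\in U_i(X)}s_Y(u,u)=0.
\end{equation}
\end{proposition}

\begin{proof}
Consider the matrix with entries $(d_X/D)^{1/2}d_Ys_Y(u,v)$. Its rows are indexed by the triples $(X,u,v)$ in \eqref{eqn:column norm}, and its columns by $Y\in\Irr(\E_{ij})$. It is square by \eqref{eqn:rank}.

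Let $X,X'\in\Irr(\B)$, $u\in U_i(X)$, and $u'\in U_i(X')$. By Schur's lemma and the trace identity, $\Phi_i(uu'^\dagger)$ equals $d_X^{-1}\id_X$ if $(X,u)=(X',u')$, and is zero otherwise. So \eqref{eqn:coefficient} says that the rows are orthonormal. The columns are then orthonormal as well, which proves \eqref{eqn:column norm}. For $i=j$ we have $s_{\be_i}(u,v)=\delta_{uv}$. Orthogonality of the columns $Y$ and $\be_i$ is therefore \eqref{eqn:vanishing}.
\end{proof}

\subsection{The state associated to a module category}

For $m\geq0$, define a finite-dimensional $C^*$-algebra and a faithful trace on it by
\[
\mathsf A_m:=\bigoplus_{X_1,\dots,X_m\in\Irr(\B)}\End_\B(X_1\ot\cdots\ot X_m),
\qquad
\tau(a):=\frac1{D^{2m}}\sum_{X_1,\dots,X_m}d_{X_1}\cdots d_{X_m}\Tr(a_{X_1,\dots,X_m}).
\]
Thus $\mathsf A_0=\mathbb C$. We embed $\mathsf A_{m-1}$ in $\mathsf A_m$ by $a\mapsto a\ot\id$. By \eqref{eqn:Gauss}, this preserves $\tau$, and $\tau(1)=1$. The trace-preserving conditional expectation onto $\mathsf A_{m-1}$ is
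\[
E(a)_{X_1,\dots,X_{m-1}}=\frac1{D^2}\sum_{Z\in\Irr(\B)}d_Z\ptr_Z(a_{X_1,\dots,X_{m-1},Z}).
\]

The same formulas, with each $X_r$ replaced by $F_i(X_r)$ and endomorphisms taken in $\E_{ii}$, define a larger tower $\mathsf A_m^i$. The embeddings $F_i:\mathsf A_m\to\mathsf A_m^i$ commute with $\tau$ and $E$. Let $p_i\in\mathsf A_1^i$ be the projection with components $\sum_{u\in U_i(X)}uu^\dagger$. By \eqref{eqn:L}, $\tau(p_i)=1/D$.

\begin{definition}
The \emph{state of $\M_i$} is given by
\[
\varphi_i(a):=D^m\,\tau\bigl(p_i^{\ot m}F_i(a)\bigr),\qquad a\in\mathsf A_m.
\]
\end{definition}

Since $\tau(p_i)=1/D$, these formulas are compatible and define a state on $\bigcup_m\mathsf A_m$. By Lemma~\ref{lem:averaging}, its density on $\mathsf A_m$ with respect to $\tau$ is
\[
\rho_{i,m}=D^m\,\Phi_i(p_i^{\ot m}).
\]

\begin{proposition}\label{prop:Gram}
We have $\tau(\rho_{i,m}\rho_{j,m})=D^{m-1}H^{(m)}_{ij}$, where
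\[
H^{(m)}_{ij}:=\sum_{Y\in\Irr(\E_{ij})}d_Y^{2-2m}.
\]
As $m\to\infty$, the number $H^{(m)}_{ij}$ tends to $\delta_{ij}|\Aut(\M_i)|$.
\end{proposition}

\begin{proof}
By definition,
\[
\tau(\rho_{i,m}\rho_{j,m})=\varphi_j(\rho_{i,m})
=\sum_{X_1,\dots,X_m}d_{X_1}\cdots d_{X_m}\sum_{u,v}v^\dagger F_j\bigl(\Phi_i(uu^\dagger)\bigr)v.
\]
Here $u=u_1\ot\cdots\ot u_m$ and $v=v_1\ot\cdots\ot v_m$, with $u_r\in U_i(X_r)$ and $v_r\in U_j(X_r)$. By \eqref{eqn:coefficient}, \eqref{eqn:multiplicative}, and \eqref{eqn:column norm}, the sum equals $D^{-1}\sum_Yd_Y^2(D/d_Y^2)^m$. This is the first assertion. In the limit only the terms with $d_Y=1$ remain, and these are the equivalences from $\M_i$ to $\M_j$.
\end{proof}

\begin{remark}
By \eqref{eqn:rank}, $H^{(1)}$ is the Gram matrix of the Lagrangian algebras. It governs the maximal stratum of $K^{\mathrm{mod}}(\B)$ in \cite[Subsection~3.3]{CN}. Up to normalization, $H^{(m)}$ is the matrix of overlaps of boundary states in genus $m$. The asymptotic orthogonality of these states, and the mass $\sum_i1/|\Aut(\M_i)|$, appear in the work of Dymarsky--Shapere \cite{DS} and Barbar \cite{Ba}.

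Lemma~\ref{lem:averaging} is the multifusion form of the conditional expectation in \cite[Section~3]{M2}. Proposition~\ref{prop:orthogonality} is a form of the orthogonality relations for tube algebras; compare \cite{Iz} and \cite[Theorem~2.13]{O2}.
\end{remark}

\section{The number of module categories}
\label{sect:number}

We keep the notation of Section~\ref{sect:states}.

\subsection{An entropy inequality}

Let $\rho,\omega\in\mathsf A_m$ be positive, with the support of $\rho$ contained in that of $\omega$. Their relative entropy is $S(\rho\|\omega):=\tau(\rho\log\rho)-\tau(\rho\log\omega)$. We use its monotonicity under conditional expectations \cite{Li}:
\begin{equation}\label{eqn:monotonicity}
S(\rho\|\omega)\geq S\bigl(E(\rho)\|E(\omega)\bigr).
\end{equation}

\begin{lemma}\label{lem:entropy}
Let $\varphi$ be a state on $\bigcup_m\mathsf A_m$, with densities $\rho_m\in\mathsf A_m$. Let $\Pi_m\in\mathsf A_m$ be projections with $\varphi(\Pi_m)=1$. Then, for every $M\geq1$,
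\[
\tau(\rho_M^2)\prod_{m=1}^M\tau(\rho_{m-1}\Pi_m)\geq1.
\]
\end{lemma}

\begin{proof}
Put $S_m:=\tau(\rho_m\log\rho_m)$, so that $S_0=0$. The support of $\rho_m$ is contained in $\Pi_m$, hence $S(\rho_m\|\Pi_m)=S_m$. Also $E(\rho_m)=\rho_{m-1}$. By \eqref{eqn:monotonicity} and Jensen's inequality,
\[
S_m\geq S_{m-1}-\varphi\bigl(\log E(\Pi_m)\bigr)
\geq S_{m-1}-\log\varphi\bigl(E(\Pi_m)\bigr)
=S_{m-1}-\log\tau(\rho_{m-1}\Pi_m).
\]
Jensen's inequality also gives $S_M=\varphi(\log\rho_M)\leq\log\tau(\rho_M^2)$. Summing over $m$ proves the lemma.
\end{proof}

\subsection{Vectors fixed by pure braids}

The pure braid group on $m$ strands maps to the unitary group of each component $\End_\B(X_1\ot\cdots\ot X_m)$. Define a projection $\Pi_m\in\mathsf A_m$ as follows. Its component is zero if $\theta_{X_m}\neq1$. Otherwise it is the kernel projection of $\sum_\beta(1-\beta)^\dagger(1-\beta)$, where $\beta$ runs over a finite generating set of the pure braid group. Thus $\beta\Pi_m=\Pi_m=\Pi_m\beta$ for every pure braid $\beta$. Note that $\Pi_m$ does not depend on a module category.

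Put
\begin{equation}\label{eqn:b}
b:=\frac1D\sum_{X\in\Irr(\B),\ \theta_X=1}d_X^2.
\end{equation}
We have $b\geq1$ by \eqref{eqn:L}, since $n_i(X)\leq d_X$.

\begin{proposition}\label{prop:halving}
For every $i$ and every $m\geq1$,
\[
\varphi_i(\Pi_m)=1,\qquad
\tau(\rho_{i,m-1}\Pi_m)\leq\frac1D\Bigl(1+\frac{b-1}{2^{m-1}}\Bigr).
\]
\end{proposition}

\begin{proof}
We work in $\E_{ii}$, omit $F_i$ from the notation, and write $p=p_i$. Let $X,Z\in\Irr(\B)$ and $u\in U_i(X)$. Naturality of the half-braiding of $Z$ gives
\begin{equation}\label{eqn:pass}
c_{Z,X}(\id_Z\ot u)=u\ot\id_Z.
\end{equation}
Hence a braid merely permutes the factors of $u_1\ot\cdots\ot u_m$, and a pure braid fixes this morphism. Together with \eqref{eqn:L}, this shows that $\Pi_mp^{\ot m}=p^{\ot m}$. So $\varphi_i(\Pi_m)=1$.

Since $F_i$ commutes with $E$, we have
\begin{equation}\label{eqn:split}
\tau(\rho_{i,m-1}\Pi_m)=D^{m-1}\tau\bigl((p^{\ot(m-1)}\ot1)\Pi_m\bigr)
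=\frac1D+D^{m-1}\tau(q\,\Pi_m),
\end{equation}
where $q:=p^{\ot(m-1)}\ot(1-p)$. It remains to estimate $\tau(q\,\Pi_m)$.

Consider the average of the two crossings,
\[
K:=\tfrac12\bigl(c_{X,Z}+c_{Z,X}^{-1}\bigr):X\ot Z\longrightarrow Z\ot X.
\]
Fix a component $(X_1,\dots,X_{m-1},Z)$ with $\theta_Z=1$. Move $Z$ to the left past each $X_r$ by means of $K$. This gives a morphism
\[
T:X_1\ot\cdots\ot X_{m-1}\ot Z\longrightarrow Z\ot X_1\ot\cdots\ot X_{m-1}.
\]
It is an average of $2^{m-1}$ braids with the same permutation. Thus $T=\beta_0T'$, where $\beta_0$ is a braid and $T'$ is an average of pure braids. Since $\Pi_mT'=\Pi_m$, on this component we have
\begin{equation}\label{eqn:domination}
\Pi_m=T'^\dagger\Pi_mT'\leq T'^\dagger T'=T^\dagger T.
\end{equation}

Let $w:Y\to Z$ be an isometry in $\E_{ii}$, with $Y$ simple and $Y\not\cong\be_i$. By \eqref{eqn:pass} and naturality of the half-braiding of $X$,
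\[
K(u\ot w)=(w\ot\id_X)\,k_u,\qquad
k_u:=\tfrac12\bigl(\sigma_X(Y)(u\ot\id_Y)+\id_Y\ot u\bigr):Y\longrightarrow Y\ot X.
\]
So the moving strand stays in the summand $Y$, whichever crossing is used. We have $k_u^\dagger k_u=\kappa_u\id_Y$ with $\kappa_u=\frac12(1+\re s_Y(u,u))$. By \eqref{eqn:L} and \eqref{eqn:vanishing},
\begin{equation}\label{eqn:half}
\sum_{X\in\Irr(\B)}d_X\sum_{u\in U_i(X)}\kappa_u=\frac D2.
\end{equation}
For $\xi=u_1\ot\cdots\ot u_{m-1}\ot w$, iteration gives
\[
T\xi=(w\ot\id)(k_{u_1}\ot\id)\cdots(k_{u_{m-2}}\ot\id)\,k_{u_{m-1}},
\qquad
\Tr(\xi^\dagger T^\dagger T\xi)=d_Y\,\kappa_{u_1}\cdots\kappa_{u_{m-1}}.
\]

The component of $q$ is the sum of the projections $\xi\xi^\dagger$. Here $u_r\in U_i(X_r)$, and $w$ runs over an orthogonal decomposition of the image of $1-p$ in $Z$. The dimensions $d_Y$ of these summands add up to $d_Z-n_i(Z)$. Using \eqref{eqn:domination}, \eqref{eqn:half}, and \eqref{eqn:L}, we obtain
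\[
\tau(q\,\Pi_m)\leq\frac1{D^{2m}}\Bigl(\frac D2\Bigr)^{m-1}\sum_{\theta_Z=1}d_Z\bigl(d_Z-n_i(Z)\bigr)
=\frac{b-1}{D^m\,2^{m-1}}.
\]
Substituting this in \eqref{eqn:split} completes the proof.
\end{proof}

\subsection{The mass inequality}

The function $\Psi$ of \eqref{eqn:Psi} is increasing. We will use the numerical bound $\prod_{j\geq1}(1+2^{-j})<2.39$.

\begin{lemma}\label{lem:Psi}
For $x\geq1$ we have $\Psi(x)\leq13\,x^{(\log x-1)/2}$.
\end{lemma}

\begin{proof}
Write $\ell=\log x=k+t$, with $k$ an integer and $0\leq t<1$. Then
\[
\Psi(x)\leq\prod_{m\geq1}(1+2^{\ell-m})
\leq2^{k\ell-k(k+1)/2}\prod_{j\geq0}(1+2^{-t-j})(1+2^{t-1-j}).
\]
The exponent of $2$ equals $\frac12\ell(\ell-1)+\frac12t(1-t)\leq\frac12\ell(\ell-1)+\frac18$. The last product is log-convex in $t$, and is less than $2\cdot2.39^2$ at $t=0$ and $t=1$. Finally, $2^{9/8}\cdot2.39^2<13$.
\end{proof}

\begin{theorem}\label{thm:mass}
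Let $\A$ be a unitary fusion category of dimension $D$, and let $b$ be given by \eqref{eqn:b}. Then
\[
N(\A)\ \leq\ \sum_{i=1}^N\frac{D}{|\Aut(\M_i)|}\ \leq\ \Psi(2b-1)\ \leq\ \Psi(D)\ \leq\ 13\,D^{(\log D-1)/2}.
\]
\end{theorem}

\begin{proof}
The first inequality holds because $|\Aut(\M_i)|\leq D$, and the last is Lemma~\ref{lem:Psi}. On the unit circle, the indicator function of $\{1\}$ is at most $\frac12(1+\re\theta)$. So \eqref{eqn:Gauss} gives $2b-1\leq D$, which proves the third inequality.

For the second, let $w_1,\dots,w_N$ be nonnegative numbers with sum $1$, and put $\varphi:=\sum_iw_i\varphi_i$. Both assertions of Proposition~\ref{prop:halving} are preserved by convex combinations, so they hold for $\varphi$. Lemma~\ref{lem:entropy} and Proposition~\ref{prop:Gram} give
\[
\frac1D\Bigl(\sum_{i,j}w_iw_jH^{(M)}_{ij}\Bigr)\prod_{m=1}^M\Bigl(1+\frac{b-1}{2^{m-1}}\Bigr)\geq1.
\]
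Letting $M\to\infty$, we find
\[
\Psi(2b-1)\sum_iw_i^2\,|\Aut(\M_i)|\geq D.
\]
Take $w_i$ proportional to $1/|\Aut(\M_i)|$. The sum on the left then equals $\bigl(\sum_i1/|\Aut(\M_i)|\bigr)^{-1}$, as required.
\end{proof}

\begin{corollary}\label{cor:modular}
Let $\B$ be any unitary modular category, and put $\Delta:=\dim\B$.
\begin{enumerate}
\item The rank of $K^{\mathrm{mod}}(\B)$, the number of connected \'etale algebras in $\B$, and the order of $\Aut^{\mathrm{br}}(\B)$ are each at most $\Psi(\Delta)$.
\item The number of Lagrangian algebras in $\B$ is at most $\Psi(\sqrt\Delta)$.
\end{enumerate}
Algebras are counted up to isomorphism.
\end{corollary}

\begin{proof}
The rank is $N(\B)$. Indecomposable $\B$-module categories correspond to isomorphism classes of triples $(A_1,A_2,\phi)$, where $A_1,A_2$ are connected \'etale algebras and $\phi$ is a braided equivalence of their categories of local modules \cite[Section~3.2]{DNO}. The maps $A\mapsto(A,A,\id)$ and $\phi\mapsto(\be,\be,\phi)$ are injective on isomorphism classes. This proves (1).

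If $\B$ contains a Lagrangian algebra $L$, then $L$ is isomorphic to a Q-system \cite{CGGH}. So $\B\simeq\Z(\B_L)$ with $\B_L$ unitary of dimension $\sqrt\Delta$, and $\B$ has $N(\B_L)$ Lagrangian algebras \cite{DMNO}.
\end{proof}

\begin{corollary}\label{cor:Hopf}
The Brauer--Picard group of a unitary fusion category $\A$ of dimension $D$ has order at most $\Psi(D^2)$. A $C^*$-Hopf algebra of finite dimension $n$ has at most $\Psi(n)$ gauge classes of twists.
\end{corollary}

\begin{proof}
The Brauer--Picard group is $\Aut^{\mathrm{br}}(\Z(\A))$ \cite[Theorem~1.1]{ENO2}. Gauge classes of twists of a Hopf algebra correspond to module categories of rank one over its representation category.
\end{proof}

\begin{remark}
Finiteness of $N(\A)$ is proved in \cite{ENO1}, and finiteness of the number of Q-system structures in \cite{IK}. We know of no earlier general bound which is subexponential in $D$. Since $N(\A)$ is Galois invariant, the bound $N(\A)\leq\Psi(D)$ also holds for Galois conjugates of unitary categories, with $D$ the Frobenius--Perron dimension.

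Two ideas in the proof come from elsewhere. Counting by adding up conditional entropies is standard in combinatorics; see, for example, \cite{Ra}. The average $T$ over all choices of crossings is modeled on the random subproducts $g_1^{\epsilon_1}\cdots g_m^{\epsilon_m}$ of Erd\H{o}s and R\'enyi \cite{ER}.
\end{remark}

\section{The number of subalgebras}
\label{sect:subalgebras}

In this section the ambient category is any rigid $C^*$-tensor category with simple unit. It need not be braided, and it may have infinitely many simple objects. We attach a unit vector $x$ to each subalgebra of a fixed algebra. We then construct a contraction, independent of the subalgebra, which takes $x^{\ot m}$ to $x^{\ot(m+1)}$ with exponentially small error. It follows that a few copies of $x$ distinguish the subalgebras almost as well as arbitrarily many do.

\subsection{Q-systems and convolution}

Let $(Q,\mu,\eta)$ be a \emph{connected Q-system} of dimension $n$. This means that $Q$ is an algebra whose unit $\eta$ is an isometry spanning $\Hom(\be,Q)$, that $\mu^\dagger$ is a morphism of $Q$-bimodules, and that $\mu^\dagger\eta$ is a standard solution of the conjugate equations. Put $R:=\End(Q)$. The last condition gives $\Tr(x)=\eta^\dagger\mu(x\ot1)\mu^\dagger\eta$ for $x\in R$.

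\begin{definition}
A \emph{sub-Q-system} of $Q$ is an orthogonal projection $P\in R$ such that
\begin{equation}\label{eqn:sub}
P\eta=\eta,\qquad P\mu(P\ot1)=\mu(P\ot P)=P\mu(1\ot P).
\end{equation}
Its \emph{dimension} is $h_P:=\Tr(P)\in[1,n]$.
\end{definition}

These are the biprojections of Bisch \cite{Bi}. The convolution of $x,y\in R$ is $x*y:=\mu(x\ot y)\mu^\dagger$.

\begin{lemma}\label{lem:convolution}
Let $x,y\in R$, and let $P$ be a sub-Q-system.
\begin{enumerate}
\item We have $x*1=\Tr(x)1$ and $\Tr(x*y)=\Tr(x)\Tr(y)$.
\item If $x,y\in PR$, then $x*y\in PR$ and $P*y=\Tr(y)P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The morphism $x*1$ is right $Q$-linear, so it is a scalar by connectedness. The scalar is $\eta^\dagger(x*1)\eta=\Tr(x)$. Next, $\mu^\dagger\mu=(\mu\ot1)(1\ot\mu^\dagger)$. So the partial trace of $(1\ot y)\mu^\dagger\mu$ over the second factor is $\mu(1\ot v)$, where $v:\be\to Q$ is the partial trace of $(1\ot y)\mu^\dagger$. By connectedness $v=(\eta^\dagger v)\eta=\Tr(y)\eta$. Therefore $\Tr(x*y)=\Tr((x\ot y)\mu^\dagger\mu)=\Tr(x)\Tr(y)$.

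(2) By \eqref{eqn:sub}, $P\mu(P\ot P)=\mu(P\ot P)$, so $x*y\in PR$. Put $z:=(P*y)^\dagger=P*y^\dagger$. Then $z=zP$. The Frobenius identity, \eqref{eqn:sub}, and associativity give $z\mu(P\ot1)=\mu(P\ot z)$. Composing with $1\ot\eta$, we obtain $zP=\mu(P\ot z\eta)$. This is a multiple of $P$ by connectedness. The scalar is found by taking traces.
\end{proof}

Regard $R$ as a Hilbert space $\mathcal H$ with inner product $\langle x,y\rangle=\Tr(xy^\dagger)$. From now on, tensor products of elements of $\mathcal H$ or $R$ are taken over $\mathbb C$, except when they are composed with $\mu$. Define
\[
J_1,J_2:\mathcal H\ot\mathcal H\longrightarrow\Hom(Q\ot Q,Q),\qquad
J_1(x\ot y):=\mu(x\ot y),\qquad J_2(x\ot y):=y\,\mu(x\ot1).
\]
By Lemma~\ref{lem:convolution}(1), both maps are isometries for the trace inner product. Hence $W:=J_2^\dagger J_1$ is a contraction of $\mathcal H\ot\mathcal H$. Its matrix coefficients are
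\begin{equation}\label{eqn:W}
\langle W(x\ot y),x'\ot y'\rangle=\bigl\langle(xx'^\dagger)*y,\ y'\bigr\rangle.
\end{equation}
In particular, $W$ commutes with right multiplication by $R$ on the first factor.

For a sub-Q-system $P$, put
\[
x_P:=h_P^{-1/2}P,\qquad \mathcal K_P:=\{y\in PR\mid\Tr(y)=0\}.
\]
Then $x_P$ is a unit vector of $\mathcal H$.

\begin{lemma}\label{lem:W}
The vector $x_P\ot x_P$ is fixed by $W$ and by $W^\dagger$. The subspace $W(x_P\ot\mathcal K_P)$ is contained in $\mathcal H\ot\mathcal K_P$ and is orthogonal to $x_P\ot\mathcal H$.
\end{lemma}

\begin{proof}
By \eqref{eqn:sub}, $J_1(P\ot P)=J_2(P\ot P)$, which gives the first assertion. Let $y\in\mathcal K_P$. By \eqref{eqn:W}, pairing the first factor of $W(P\ot y)$ with $x'$ gives $(Px'^\dagger)*y$. By Lemma~\ref{lem:convolution}, this element lies in $\mathcal K_P$, and it vanishes for $x'=P$.
\end{proof}

\subsection{Approximate copying}

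\begin{proposition}\label{prop:copying}
For each $m\geq1$ there is a contraction $V_m:\mathcal H^{\ot m}\to\mathcal H^{\ot(m+1)}$, commuting with right multiplication by $R^{\ot m}$ on the first $m$ factors, such that every sub-Q-system $P$ satisfies
\[
\bigl\|V_mx_P^{\ot m}-x_P^{\ot(m+1)}\bigr\|\leq(h_P/2^m)^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $W_j$ be the operator $W$ acting on the factors $j$ and $m+1$. Put $e:=\eta\eta^\dagger$, which is a unit vector of $\mathcal H$, and define
\[
T:\mathcal H^{\ot m}\longrightarrow\mathcal H^{\ot(m+1)},\qquad
T\zeta:=\frac{1+W_m}2\cdots\frac{1+W_1}2\,(\zeta\ot e).
\]
Let $T=V_m|T|$ be the polar decomposition. The right actions of $R^{\ot m}$ are $*$-representations intertwined by $T$, so they are also intertwined by $V_m$.

Fix $P$, and write $x=x_P$ and $\alpha=h_P^{-1/2}$. We have $e=\alpha x+\xi$, where $\xi=e-P/h_P$ lies in $\mathcal K_P$, is orthogonal to $x$, and has norm at most $1$. By Lemma~\ref{lem:W}, the operators $W_j$ and $W_j^\dagger$ fix $x^{\ot(m+1)}$. Hence
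\begin{equation}\label{eqn:adjoint}
T^\dagger x^{\ot(m+1)}=\alpha x^{\ot m}.
\end{equation}

Now apply the operators $\frac12(1+W_j)$ in turn to $x^{\ot m}\ot\xi$. By Lemma~\ref{lem:W} and induction, the vector $\zeta_j$ obtained before step $j$ lies in $\mathcal H^{\ot(j-1)}\ot x^{\ot(m-j+1)}\ot\mathcal K_P$, and $W_j\zeta_j$ is orthogonal to $\zeta_j$. Since $W_j$ is a contraction, step $j$ multiplies the squared norm by at most $\frac12$. Therefore
\begin{equation}\label{eqn:direct}
\bigl\|Tx^{\ot m}-\alpha x^{\ot(m+1)}\bigr\|\leq2^{-m/2}.
\end{equation}

Put $C:=\alpha^{-1}(TT^\dagger)^{1/2}=\alpha^{-1}V_mT^\dagger$. By \eqref{eqn:adjoint},
\[
Cx^{\ot(m+1)}=V_mx^{\ot m},\qquad C^2x^{\ot(m+1)}=\alpha^{-1}Tx^{\ot m}.
\]
The operator $C$ is positive, and $|s-1|\leq|s^2-1|$ for $s\geq0$. By the spectral theorem and \eqref{eqn:direct},
\[
\bigl\|(C-1)x^{\ot(m+1)}\bigr\|\leq\bigl\|(C^2-1)x^{\ot(m+1)}\bigr\|\leq\alpha^{-1}2^{-m/2}.\qedhere
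\]
\end{proof}

\subsection{Sub-Q-systems and intermediate subfactors}

\begin{theorem}\label{thm:sub}
Let $Q$ be a connected Q-system of dimension $n$. For every $m\geq4$,
\begin{equation}\label{eqn:Kraft}
\sum_{P:\ h_P\leq2^{m-4}}\Bigl(\frac{h_P}{n}\Bigr)^m\leq47.
\end{equation}
The total number of sub-Q-systems of $Q$ is at most $150\,(32n)^{\frac14\log(32n)}$.
\end{theorem}

\begin{proof}
It suffices to prove \eqref{eqn:Kraft} with $P$ running over a finite set of sub-Q-systems with $h_P\leq2^{m-4}$. For $M>m$, put $V:=V_{M-1}\cdots V_m$. By Proposition~\ref{prop:copying},
\[
\bigl\|Vx_P^{\ot m}-x_P^{\ot M}\bigr\|\leq\sum_{j\geq m}(h_P/2^j)^{1/2}\leq\delta:=\frac{2+\sqrt2}4.
\]
Distinct nonzero projections are not proportional, so $|\langle x_P,x_{P'}\rangle|<1$ for $P\neq P'$. The Gram matrix of the vectors $x_P^{\ot(M-m)}$ thus tends to the identity as $M\to\infty$. Given $0<\epsilon<1-\delta$, choose $M$ and orthonormal vectors $z_P\in\mathcal H^{\ot(M-m)}$ with $|\langle x_P^{\ot(M-m)},z_P\rangle|\geq1-\epsilon$.

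The operator $(1\ot z_P^\dagger)V$ on $\mathcal H^{\ot m}$ commutes with right multiplication. It is therefore left multiplication by an element $a_P\in R^{\ot m}$. Since $V$ is a contraction and the $z_P$ are orthonormal, $\sum_Pa_P^\dagger a_P\leq1$. On the other hand, $\|a_Px_P^{\ot m}\|\geq1-\epsilon-\delta$, so
\[
\Tr(a_P^\dagger a_P)\geq\Tr(a_P^\dagger a_PP^{\ot m})\geq(1-\epsilon-\delta)^2\,h_P^m.
\]
Here $\Tr$ is the product trace on $R^{\ot m}$, for which $\Tr(1)=n^m$. Sum over $P$ and let $\epsilon\to0$. Since $(1-\delta)^{-2}<47$, this proves \eqref{eqn:Kraft}.

Put $\ell:=\log n$. For $j\geq0$, apply \eqref{eqn:Kraft} with $m=j+4$. The number of $P$ with $2^{j-1}<h_P\leq2^j$ is at most
\[
47\cdot2^{(\ell+1-j)(j+4)}=47\cdot2^{(\ell+5)^2/4}\cdot2^{-(j-(\ell-3)/2)^2}.
\]
The sum of the last factor over $j$ is at most $2\sum_{t\geq0}2^{-t^2}<3.14$, and $47\cdot3.14<150$.
\end{proof}

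\begin{corollary}\label{cor:subfactors}
An irreducible inclusion of $\mathrm{II}_1$ factors of finite index $n$ has at most $150\,(32n)^{\frac14\log(32n)}$ intermediate subfactors. The same bound holds for the number of left coideal $*$-subalgebras of a $C^*$-Hopf algebra of dimension $n$.
\end{corollary}

\begin{proof}
For such an inclusion $M_0\subset M_1$, the bimodule $L^2(M_1)$ is a connected Q-system of dimension $n$ in the category of finite index $M_0$-bimodules. An intermediate subfactor is determined by its Jones projection. This projection satisfies \eqref{eqn:sub}, because a conditional expectation is a bimodule map. For the crossed product by an outer action of a finite-dimensional $C^*$-Hopf algebra, the intermediate subfactors correspond to coideal $*$-subalgebras \cite{ILP}.
\end{proof}

\begin{remark}
Finiteness of the lattice of intermediate subfactors is due to Watatani \cite{Wa}. Longo \cite{Lo} obtained the bound $(n^2)^{n^2}$, and Bakshi--Das--Liu--Ren \cite{BDLR} lowered it to $9^n$ by estimating angles. For subgroups of a group of order $n$, the bound $n^{(1/4+o(1))\log n}$ is due to Borovik--Pyber--Shalev \cite{BPS}.

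In the Hopf algebra case, $W$ is the multiplicative unitary. The equation $W(x\ot x)=x\ot x$ is the one used by Baaj--Blanchard--Skandalis \cite{BBS} to describe coideals. Identifying a subgroup from a few copies of a quantum state is the subject of \cite{EHK}. There a bound on the number of subgroups is an input, whereas here it is the conclusion.
\end{remark}

\section{Extremal categories from classical geometry}
\label{sect:extremal}

\subsection{Elementary abelian $2$-groups}

Let $G=\mathbb F_2^k$ with $k\geq1$, and let $\omega$ be a $3$-cocycle on $G$. An indecomposable module category over $\Vect_G^\omega$ is given by a subgroup $H$ on which the class of $\omega$ is trivial, together with an element of a torsor over $H^2(H,\mathbb C^\times)$ \cite{O1}. For trivial $\omega$, distinct pairs give inequivalent module categories. By the $q$-binomial theorem,
\begin{equation}\label{eqn:Nk}
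N(\Vect_G^\omega)\leq\sum_{r=0}^k\binom kr_{\!2}2^{r(r-1)/2}=\prod_{j=0}^{k-1}(1+2^j)=:N_k,
\end{equation}
with equality exactly when the class of $\omega$ is trivial. This is the number of maximal totally singular subspaces of a split quadratic space of dimension $2k$ over $\mathbb F_2$; compare \cite[Section~4]{CN}, where odd primes are treated. We have
\[
N_k\leq\Psi(2^k)\leq N_k\prod_{j\geq1}(1+2^{-j})<2.39\,N_k.
\]
So Theorem~\ref{thm:mass} and Corollary~\ref{cor:modular}(2) are sharp up to the factor $2.39$.

The modular category $\B=\Z(\Vect_G)$ has dimension $\Delta=4^k$ and is tensor equivalent to $\Vect_{\mathbb F_2^{2k}}$. Thus $K^{\mathrm{mod}}(\B)$ has rank $N_{2k}$. Moreover, $\Aut^{\mathrm{br}}(\B)=O^+_{2k}(\mathbb F_2)$ \cite{ENO2} has order
\[
2^{k(k-1)+1}(2^k-1)\prod_{j=1}^{k-1}(4^j-1)\ \geq\ \tfrac23\,\Delta^{(\log\Delta-1)/2}.
\]
The group algebra of $G$ has $2^{k(k-1)/2}$ gauge classes of twists. Hence the bounds for the rank, for autoequivalences, and for twists in Corollaries~\ref{cor:modular} and~\ref{cor:Hopf} are sharp up to constant factors.

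Finally, $G$ has at least $2^{\lfloor k^2/4\rfloor}$ subgroups. So the constant $1/4$ in Theorem~\ref{thm:sub} and Corollary~\ref{cor:subfactors} is optimal.

\subsection{The exact maximum}

The dependence of Theorem~\ref{thm:mass} on $b$ separates these examples from all other categories.

\begin{lemma}\label{lem:gap}
Let $\A$ be a unitary fusion category of dimension $D$. Suppose that $\A$ is not of the form $\Vect_G^\omega$ with $G=\mathbb F_2^j$, $j\geq0$. Then $2b-1\leq0.964\,D$.
\end{lemma}

\begin{proof}
By \cite[Theorem~4.1]{NS}, the second Frobenius--Schur indicator $\nu_2(Y)$ of $Y\in\Irr(\A)$ is $D^{-1}$ times the trace of $\theta^2$ on the object of $\Z(\A)$ induced from $Y$. Multiplying by $d_Y/D$ and summing, we get
\[
\gamma:=\frac1{D^2}\sum_{X\in\Irr(\Z(\A))}d_X^2\theta_X^2=\frac1D\sum_{Y\in\Irr(\A)}d_Y\nu_2(Y).
\]
Here $\nu_2(Y)\in\{0,\pm1\}$, and $\nu_2(Y)=0$ unless $Y$ is self-dual.

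Let $G$ be the group of invertible objects of $\A$. If $\A$ is pointed, then $G$ is not an elementary abelian $2$-group. At most three quarters of the elements of such a group have square $1$, so $\gamma\leq\frac34$.

Otherwise, let $Y$ be a noninvertible simple object. Every element of its stabilizer in $G$ occurs in $Y\ot Y^*$, so the orbit of $Y$ contributes at least $|G|$ to $D$. Thus $|G|\leq D/2$. Noninvertible simple objects have dimension at least $\sqrt2$, hence
\[
\gamma\leq\frac{|G|}D+\frac1{\sqrt2}\Bigl(1-\frac{|G|}D\Bigr)\leq\frac12+\frac1{2\sqrt2}<0.854.
\]

On the unit circle, the indicator function of $\{1\}$ is at most
\[
\tfrac14(1+\re\theta)^2=\tfrac38+\tfrac12\re\theta+\tfrac18\re(\theta^2).
\]
By \eqref{eqn:Gauss}, it follows in both cases that $2b-1\leq\frac14(3+\gamma)D\leq0.964\,D$.
\end{proof}

\begin{theorem}\label{thm:extremal}
Let $k\geq26$, and let $\A$ be a unitary fusion category of dimension at most $2^k$. Then
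\[
N(\A)\leq\prod_{j=0}^{k-1}(1+2^j),
\]
with equality if and only if $\A\simeq\Vect_{\mathbb F_2^k}$.
\end{theorem}

\begin{proof}
For $\A=\Vect^\omega_{\mathbb F_2^j}$ with $j\leq k$, the assertion follows from \eqref{eqn:Nk}. In every other case, Theorem~\ref{thm:mass} and Lemma~\ref{lem:gap} give
\[
\frac{N(\A)}{N_k}\leq\frac{\Psi(0.964\cdot2^k)}{N_k}
\leq2.39\prod_{j=0}^{k-1}\Bigl(1-0.036\,\frac{2^j}{1+2^j}\Bigr)
\leq2.39\,e^{-0.036(k-1.3)}.
\]
The last step uses $\sum_{j\geq0}(1+2^j)^{-1}<1.3$. The right-hand side is less than $1$ for $k\geq26$.
\end{proof}

\begin{corollary}
Among unitary modular categories of dimension at most $4^k$, the category $\Z(\Vect_{\mathbb F_2^k})$ has a module Grothendieck ring of maximal rank if $k\geq13$. If $k\geq26$, it is the unique one with the largest number of Lagrangian algebras.
\end{corollary}

\begin{proof}
For the first assertion, apply Theorem~\ref{thm:extremal} to the underlying fusion category, with $2k$ in place of $k$. For the second, apply it to the category of modules over a Lagrangian algebra, as in the proof of Corollary~\ref{cor:modular}.
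\end{proof}

\end{document}
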